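\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Res}{\mathcal R}
\newcommand{\head}[1]{\vspace{4pt}\noindent{\bf #1.}}

\title{Sampling Trees and Tree-Weighted Partitions\\ of Planar Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cannon, Pankow, Pegden and Tucker-Foltz showed that the balanced 2-partition obtained by splitting a uniformly random spanning tree can be sampled in expected linear time, without generating the tree. Their theorem covers simply connected subgraphs of lattices on which random walk behaves as it does on the square grid. For the whole tree they need $O(n\log n)$ time, and they point out that no linear-time sampler is known even for grids.

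We show that the whole tree can be sampled exactly in expected linear time, on every planar graph and with arbitrary positive edge weights. Their partition theorem therefore holds for all planar graphs, with any vertex populations, any number of parts and, for two parts, any balance tolerance. The algorithm simulates no random walks. It reads the tree off the equilibrium of a nonlinear electrical network with random phases, which it computes by pivoting along a hierarchy of cycle separators. The main step of the analysis shows that joining two regions of size $r$ takes $O(r^{1-\varepsilon})$ pivots in expectation.
\end{abstract}

\section{Introduction}

A political districting plan is usually modeled as a partition of a planar graph into connected parts of equal population. To judge a plan, one compares it with an ensemble of random plans, and the standard ways of producing such ensembles cut random spanning trees into pieces~\cite{RevReCom,ReCom}. For a tree $T$, let $b(T)$ be the partition into two equal halves obtained by deleting one edge, or $\bot$ if no edge does this. Let $\tau$ be a uniformly random spanning tree of $G$, and let $t(\cdot)$ count spanning trees. Conditioned on not being $\bot$, the partition $b(\tau)$ has the \emph{tree-weighted} distribution
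\[
\overline\pi(P_1,P_2)\ \propto\ t(G[P_1])\cdot t(G[P_2])\cdot|E(P_1,P_2)|.
\]
Each step of a recombination Markov chain merges two districts and samples $b(\tau)$ on their union.

\head{Sampling Methods for Grid-Like Graphs}
Cannon, Pankow, Pegden and Tucker-Foltz~\cite{CPPT} sample $b(\tau)$ in expected time $O(n)$ on $n$-vertex \emph{grid-like} graphs. These are simply connected subgraphs of an infinite plane lattice that has bounded primal and dual degrees, short dual edges and bounded density, and that satisfies two hypotheses on its dual random walk. Their algorithm generates only the part of $\tau$ that decides $b(\tau)$, and completing the tree takes $O(n\log n)$ time. They ask how to handle regions with holes, and they raise the question of a lower bound showing that the tree is harder to sample than the partition.

\subsection{Our Contributions}

We remove all of these hypotheses other than planarity, and we show that on planar graphs the tree is no harder than the partition.

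\head{Spanning Tree Sampling}
Our main result is the following. Parallel edges are allowed.

\begin{theorem}\label{thmMain}
Let $G$ be a connected planar graph with $m$ edges and arbitrary positive edge weights $w_e$. A spanning tree $T$ can be sampled with probability exactly proportional to $\prod_{e\in T}w_e$ in expected time $O(m)$.
\end{theorem}

\noindent The bound is optimal, and its constant is absolute. For real weights we use the real RAM with square roots and uniform random reals. For unweighted graphs, and for integer weights of $O(\log m)$ bits, the theorem holds on the ordinary word RAM with random words (Appendix~\ref{appPrecision}).

\head{Exactly Balanced Partitions}
Give the vertices positive populations. Let $b_k(T)$ be the partition into $k$ parts of equal population obtained by deleting $k-1$ edges of $T$, or $\bot$ if there is none. The next result extends the main theorem of~\cite{CPPT}, which treats $k=2$ and unit populations on grid-like graphs.

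\begin{theorem}\label{thmExact}
For every connected planar graph, all positive populations and every $k$, one can sample $b_k(\tau)$ exactly in expected time $O(m)$.
\end{theorem}

\head{Approximately Balanced 2-Partitions}
Call a 2-partition \emph{$q$-balanced} if each part is within $q$ of half the total population. The linear bound of~\cite{CPPT} needs $q=O(n/\log n)$. Here $q$ is unrestricted.

\begin{theorem}\label{thmApprox}
For every connected planar graph and every $q$, in expected time $O(m)$ one can sample $\tau$, count the edges whose removal gives a $q$-balanced partition, and choose one of them uniformly if there are any.
\end{theorem}

\noindent These results are asymptotic. The constants in our proof are very large, and we have not implemented the algorithm. As in~\cite{CPPT}, the probability of the outcome $\bot$ is unchanged.

\subsection{Related work}

\head{Sampling Spanning Trees}
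On the square grid, Wilson's algorithm~\cite{Wilson} takes $O(n\log n)$ time, and determinant methods take $O(n^{3/2})$ time on all planar graphs~\cite{WilsonPlanar}. On general graphs, Schild~\cite{Schild} samples exactly in time $m^{1+o(1)}$, and Anari, Liu, Oveis Gharan, Vinzant and Vuong~\cite{ALOVV} sample approximately in time $O(m\log^2m)$. A recent account is in~\cite{HTT}.

\head{Sampling Balanced Partitions}
On grids, a random tree is splittable with inverse polynomial probability~\cite{CPT}, but this can fail for the regions that recombination produces~\cite{Gold}. Other recent samplers avoid some of the rejections by changing the chain or the splitting rule~\cite{BUD,Bonsai}. Theorem~\ref{thmMain} applies to any such method that draws spanning trees of planar graphs.

\head{Origins of the Techniques}
Several samplers draw a uniform point of a group, torus or zonotope whose size is the number of spanning trees, and then decode that point to a tree~\cite{ABKS,BBY,BS,GBV}. Lemma~\ref{lemEquilibrium} is a representation of this kind, phrased in terms of Minty's monotone networks~\cite{Minty}. Lemma~\ref{lemCubic} adapts to general networks the third-moment method by which Lawler bounded the length of loop-erased random walk~\cite{Lawler}. Keeping a primal and a dual dynamic tree is standard in planar algorithms~\cite{EITTWY,Klein}, and our treatment of a few extra dual cycles resembles the one used on surfaces~\cite{CCE}.

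\section{Preliminaries}

\subsection{Rooted Forests and Electrical Networks}

A \emph{network} is a finite multigraph with positive edge weights, viewed as conductances. We write $\deg_w(z)$ for the total weight at a vertex $z$, and $w(F)=\prod_{e\in F}w_e$. A \emph{root set} $B$ is a vertex set that meets every component. A \emph{$B$-forest} is a spanning forest with exactly one root in each tree. The \emph{random $B$-forest} equals $F$ with probability $w(F)/Z$, where $Z$ is the normalizing sum. The \emph{branch} of a vertex is its path in $F$ to its root.

Suppose $B$ is the disjoint union of $U$ and $V$. Let $\cut(U,V)$ be the set of edges that join a tree rooted in $U$ to a tree rooted in $V$, and let $C(U,V)$ be the effective conductance between $U$ and $V$. If $C(U,V)=0$ then the cut is empty, and we ignore this trivial case. For $u\in B$ we abbreviate $\cut_u=\cut(\{u\},B-u)$ and $C_u(B)=C(\{u\},B-u)$.

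A \emph{linked forest} is a $B$-forest together with one edge of its cut. Equivalently, it is a spanning tree of the \emph{merged network}, in which $U$ and $V$ are each merged to one vertex. It contains a unique path $\gamma$ from $U$ to $V$. Probabilities involving $\gamma$ refer to a linked forest drawn in proportion to its weight.

We use Dirichlet's principle and the following standard facts, for which see~\cite{LP}.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(F1)] (Kirchhoff.) $Z$ is the determinant of the Laplacian with the rows and columns of $B$ removed. The linked forests have total weight $C(U,V)\,Z$.
\item[(F2)] (Wilson~\cite{Wilson}.) Given the branch $\eta$ of some vertex in a random rooted spanning tree, the branch of another vertex $u$ first meets $\eta$ at a point distributed as the first hit of $\eta$ by a random walk from $u$.
\item[(F3)] (Feder and Mihail~\cite{FM}.) If $B'\subseteq B$, then the random $B$-forest and the random $B'$-forest can be coupled so that the former is contained in the latter.
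\item[(F4)] (Duality.) In a connected plane network, the complement of the random spanning tree is the random spanning tree of the dual with weights $1/w_e$.
\end{enumerate}
Adding a cut edge to a forest is a bijection onto the linked forests whose path uses that edge. So (F1) gives
\begin{equation}\label{eqSwitch}
w_e\Pr[e\in\cut(U,V)]=C(U,V)\Pr[e\in\gamma].
\end{equation}

To \emph{reveal} some edges or branches is to condition on them. The conditional law is that of the random forest of a minor, in which the edges found present are contracted and those found absent are deleted.

\subsection{Planar Separators}

The first theorem is used by the algorithm. The second is used only in the analysis.

\begin{theorem}[Klein, Mozes and Sommer {\cite[Section 3]{KMS}}]\label{thmKMS}
Given a simple plane triangulation $\hat G$ with $n$ vertices, one can compute in time $O(n)$ a binary tree whose nodes $x$ carry connected subgraphs $R_x$, with $\hat G$ at the top, such that the following hold. Write $r_x$ for the number of vertices of $R_x$.
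\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] The faces of $R_x$ consist of a set $\Phi_x$ of faces of $\hat G$ and at most $12$ \emph{holes}. The top node has no holes.
\item[(b)] Each leaf has $r_x=O(1)$. Each other node comes with a simple cycle $c_x$ of length $O(\sqrt{r_x})$ in the graph obtained from $R_x$ by triangulating each hole with one new vertex. Its children are the parts of $R_x$ on the two closed sides of $c_x$, and their face sets are the two parts of $\Phi_x$.
\item[(c)] $\sum_x r_x^{\beta}=O(n)$ for every fixed $\beta<1$.
\end{enumerate}
\end{theorem}

\noindent Part (c) is an instance of the recurrence solved in~\cite[Section 2]{KMS}. A vertex of $R_x$ is \emph{interior} to $x$ if it lies on no hole, that is, if all its faces in $\hat G$ belong to $\Phi_x$. We \emph{assign} each vertex to the lowest node to which it is interior. A vertex assigned to a non-leaf $x$ lies on $c_x$. A vertex on a hole of $x$ is assigned to a proper ancestor of $x$.

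\begin{theorem}[Djidjev~\cite{Djidjev}]\label{thmDjidjev}
Every planar graph with nonnegative vertex weights and vertex costs has a vertex set of total cost $O\big((\sum_z \operatorname{cost}(z)^2)^{1/2}\big)$ whose removal leaves no component with more than $2/3$ of the total weight.
\end{theorem}

\subsection{Dynamic Trees}

Dynamic trees~\cite{GGT,ST} store a forest with one number for each direction of each edge. They support linking, cutting, rerooting, and finding roots and nearest common ancestors. Along a directed path, they can find the smallest forward number, and they can transfer a given amount from every forward number to the corresponding backward number. Each operation takes amortized time logarithmic in the size of the trees it touches.

\section{Overview of Algorithm and Analysis}

We replace Ohm's law on each edge by a staircase-shaped relation between voltage and current, shifted by an independent random phase. Ground a set $B$ of vertices. The resulting network has a unique equilibrium, and the edges that sit on vertical parts of their staircases form exactly a random $B$-forest. When every vertex is grounded, the equilibrium is trivial. We then \emph{release} the vertices one at a time, restoring equilibrium after each release by a sequence of \emph{pivots} in which one edge enters or leaves the forest. When one root remains, the forest is the desired tree.

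\begin{algorithm}[h]
\caption{\label{algMain}Samples a weighted spanning tree.}
\KwIn{A connected simple planar graph $G$ with positive weights $w$.}
extend $G$ to a triangulation $\hat G$ by virtual edges, and apply Theorem~\ref{thmKMS}\;
draw independent uniform phases $\theta_e\in(0,1)$ for the edges of $G$, and fix a vertex $\rho$\;
$B\gets$ all vertices; $F\gets\emptyset$; all potentials $\gets0$; currents $I_e\gets\sqrt{w_e}\,(\theta_e-\frac12)$\;
\For{each node $x$, children before parents}{
  \For{each vertex $u\ne\rho$ assigned to $x$, in the order of Sec.~\ref{subOrder}}{
    release $u$ by Algorithm~\ref{algRelease}\;}}
\KwRet{$F$}
\end{algorithm}

\noindent Virtual edges carry no current and appear only in the decomposition and the data structures.

While node $x$ is processed, its holes are still grounded, so all the work stays inside $R_x$. Theorem~\ref{thmKMS}(c) therefore gives linear time if each node costs $O(r_x^{\beta})$ for some $\beta<1$. We show that the expected number of pivots needed to release $u$ is at most
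\begin{equation}\label{eqPi}
\Pi_u(B):=\sum_e\sqrt{\frac{w_e}{C_u(B)}}\;\Pr[e\in\cut_u],
\end{equation}
where the probability refers to the random $B$-forest. For unit weights, this is roughly the length of the boundary of the tree of $u$.

Most of the analysis goes into bounding these boundaries. In any network with $r$ unit edges, a cut of conductance $C$ has expected size $O((rC)^{2/3})$. A separator has $C\approx\sqrt r$, so this bound is $O(r)$ and just fails to be useful. Planarity lets us apply the same inequality in the dual, where the dependence on $C$ is weaker, and this saves a small power of $r$. The dual inequality requires all the roots to lie on a few curves that no edge crosses. We arrange this inside small pieces of the graph, by revealing some branches and adding some roots.

The order of release must also be chosen with care. A uniformly random order would keep the cuts from overlapping too much, but it would scatter the remaining roots and make pivots expensive. A nested random order controls the overlap and keeps the roots in a few arcs.

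Theorem~\ref{thmMain} follows from the next two theorems, proved in Sec.~\ref{subCorrect} and Sec.~\ref{subRuntime}. To reduce to simple graphs, delete loops and merge parallel edges by adding their weights. If a merged edge is sampled, replace it by one of its constituents, chosen in proportion to weight.

\begin{theorem}\label{thmCorrect}
Algorithm~\ref{algMain} terminates almost surely, and it returns each spanning tree $T$ with probability proportional to $w(T)$.
\end{theorem}

\begin{theorem}\label{thmRuntime}
Algorithm~\ref{algMain} can be implemented to run in expected linear time.
\end{theorem}

\section{Algorithm}

\subsection{Staircase Networks}

Orient the edges arbitrarily. For a potential $\varphi$ on the vertices, let $d\varphi(e)$ be its value at the tail of $e$ minus its value at the head. For a current $I$ on the edges, let $\dv I(z)$ be the net flow out of $z$. Then $\sum_eI_e\,d\varphi(e)=\sum_z\varphi(z)\dv I(z)$. Put
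\[
p_e=\sqrt{w_e}\,d\varphi(e),\qquad q_e=I_e/\sqrt{w_e},\qquad \xi_e=q_e-p_e.
\]
The \emph{staircase} with phase $\theta$ is the increasing curve
\[
\Gamma_\theta=\big\{(p,q):\ |q-p|\le\tfrac12,\ \text{ and }\ p\equiv\theta\ \text{ or }\ q-\tfrac12\equiv\theta\pmod 1\big\}.
\]
It consists of vertical \emph{risers} and horizontal \emph{treads} of length one, which meet at \emph{corners} where $|q-p|=\frac12$. Reversing an edge turns its staircase into another staircase.

\begin{definition}
Fix a root set $B$ and potentials on $B$. An \emph{equilibrium} is a pair $(\varphi,I)$ that has these potentials, has $\dv I=0$ off $B$, and has $(p_e,q_e)\in\Gamma_{\theta_e}$ for every $e$. It is \emph{regular} if no edge is at a corner and the edges on risers form a $B$-forest.
\end{definition}

\begin{lemma}\label{lemEquilibrium}
For independent uniform phases, almost surely there is exactly one equilibrium, and it is regular. Its forest is the random $B$-forest, and $\xi$ is uniform on $[-\frac12,\frac12]^E$ and independent of the forest.
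\end{lemma}

\begin{proof}
We first show that a regular equilibrium, with forest $F$, is the only equilibrium. For any other one, marked by primes,
\[
\sum_e(p_e-p'_e)(q_e-q'_e)=\sum_z(\varphi-\varphi')(z)\,\dv(I-I')(z)=0.
\]
Each term on the left is nonnegative because staircases are increasing, so each term vanishes. For a point strictly inside a riser this forces $p_e=p_e'$, and for a point strictly inside a tread it forces $q_e=q'_e$. Thus $d\varphi=d\varphi'$ on $F$, which gives $\varphi=\varphi'$. Also $I=I'$ off $F$, which gives $I=I'$ by conservation.

Now we count regular equilibria. For each $\xi\in\mathbb R^E$, the equations $I=w\,d\varphi+\sqrt w\,\xi$ and $\dv I=0$ off $B$ have a unique solution, which is affine in $\xi$. For a $B$-forest $F$, let $\Theta_F(\xi)$ have coordinates $p_e$ for $e\in F$ and $q_e-\frac12$ for $e\notin F$. Regular equilibria with forest $F$ correspond to the points $\xi$ of the open cube with $\Theta_F(\xi)\equiv\theta$ modulo $\mathbb Z^E$.

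To compute the Jacobian of $\Theta_F$, put $j=\sqrt w\,\xi$. The map $j\mapsto(\dv j\text{ off }B,\ j\text{ off }F)$ has determinant $\pm1$, as one sees by peeling leaves of $F$. Off $B$ we have $\dv j=-L\varphi$ up to a constant, where $L$ is the Laplacian in (F1). Moreover, $I-j$ is a function of $\varphi$. Hence $j\mapsto(\varphi\text{ off }B,\ I\text{ off }F)$ has determinant $\pm1/Z$. Passing from $\varphi$ off $B$ to $d\varphi$ on $F$ has determinant $\pm1$. Restoring the factors $\sqrt{w_e}$ gives
\begin{equation}\label{eqJacobian}
|\det\Theta_F|=w(F)/Z.
\end{equation}
Since $\theta$ is uniform on the torus, the expected number of regular equilibria with forest $F$ and with $\xi$ in a subset $A$ of the cube is $\operatorname{vol}(A)\,w(F)/Z$. The expected total is therefore $1$. There is never more than one, so almost surely there is exactly one, and it has the stated law.
\end{proof}

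\subsection{Algorithm Details and Correctness}\label{subCorrect}

Between releases, the algorithm holds the equilibrium in which all roots have potential zero. To release $u$, we must bring $J:=\dv I(u)$ to zero. Algorithm~\ref{algRelease} describes the case $J<0$. If $J>0$, reverse all signs.

\begin{algorithm}[h]
\caption{\label{algRelease}Releases a root $u$ with $J<0$.}
\While{$J<0$}{
 \emph{Raise:} increase $\varphi$ uniformly on the tree of $u$ until an edge $e\in\cut_u$ reaches a corner\;
 add $e$ to $F$, creating a path from $u$ to another root\;
 \emph{Push:} send current from $u$ along this path until $J=0$ or an edge $f$ of it reaches a corner\;
 \lIf{$J<0$}{remove $f$ from $F$}}
remove $u$ from $B$\;
\end{algorithm}

Orient the edges involved away from $u$. A raise moves the cut edges to the right along their treads, and $e$ arrives at the bottom of a riser. A push moves the path edges up their risers, and $f$ arrives at the left end of a tread. After $f$ is removed, it belongs to the new $\cut_u$. So we always hold an equilibrium for $B$, with potential $t:=\varphi(u)$ at $u$ and zero at the other roots. Both $t$ and $J$ are nondecreasing, and $tJ\le0$ throughout. Each addition or removal of an edge is a \emph{pivot}.

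\begin{lemma}\label{lemPivots}
Fix $B$ and $u\in B$ with $|B|\ge2$. Almost surely, Algorithm~\ref{algRelease} meets no ties and ends at the equilibrium for $B-u$. Its expected number of pivots is at most $\Pi_u(B)$.
\end{lemma}

\begin{proof}
Let $C=C_u(B)$. Let $h$ be harmonic off $B$, with $h(u)=1$ and $h=0$ on $B-u$, so that $\sum_ew_e\,dh(e)^2=C$. In any equilibrium with potential $t$ at $u$,
\begin{equation}\label{eqJ}
J=\sum_eI_e\,dh(e)=Ct+N(\xi),\qquad\text{where }N(\xi)=\sum_e\sqrt{w_e}\,dh(e)\,\xi_e.
\end{equation}

Regard $\Theta_F$ as an affine function of $(t,\xi)$. A \emph{corner state} is a tuple $(F,e,t,\xi)$ in which $F$ is a $B$-forest, $e\in\cut_u$, $\xi$ lies in the closed cube, $\xi_e=\pm\frac12$, and $\Theta_F(t,\xi)\equiv\theta$. Every pivot happens at a corner state.

A raise that increases $t$ by one leaves $\Theta_F$ fixed and changes $\xi_e$ by $\pm\sqrt{w_e}$. So replacing the variable $\xi_e$ by $t$ multiplies the Jacobian~\eqref{eqJacobian} by $\sqrt{w_e}$. For every measurable $g\ge0$ we obtain
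\begin{equation}\label{eqCount}
\E\sum_{\text{corner states}}g(t,\xi)=\sum_e\sqrt{w_e}\,\Pr[e\in\cut_u]\sum_{\pm}\int_{\mathbb R}\E\big[g(t,\xi)\mid\xi_e=\pm\tfrac12\big]\,dt,
\end{equation}
where on the right the other coordinates of $\xi$ are independent and uniform.

By~\eqref{eqCount}, almost surely no corner state has a second edge at a corner, and none has $J=0$. At the start, $J=N(\xi)\ne0$ almost surely. Hence there are no ties and every phase has positive length, so different pivots happen at different corner states.

By~\eqref{eqJ}, the condition $tJ\le0$ confines $t$ to an interval of length $|N(\xi)|/C$. Also $\E[N^2\mid\xi_e=\pm\frac12]\le C/4$. Taking $g$ to be the indicator of $tJ\le0$, each integral in~\eqref{eqCount} is at most $1/(2\sqrt C)$, so the expected number of pivots is at most $\Pi_u(B)$. In particular the algorithm stops. It stops with $J=0$, and so at an equilibrium for $B-u$. This equilibrium is unique and regular by Lemma~\ref{lemEquilibrium}, so $F$ is its forest.
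\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCorrect}]
The initial state has $p_e=0$ and $q_e=\theta_e-\frac12$, so it is the equilibrium in which every vertex is a root. The order of release is independent of the phases. By Lemma~\ref{lemPivots}, the algorithm ends at the equilibrium for $B=\{\rho\}$. By Lemma~\ref{lemEquilibrium}, its forest is the random spanning tree.
\end{proof}

\subsection{Cuts of Random Forests}\label{subCuts}

This section bounds $\sum_u\Pi_u(B)$ for a fixed root set. Until Proposition~\ref{proSum}, the root set is the disjoint union of $U$ and $V$, and we write $C=C(U,V)$ and $\cut=\cut(U,V)$.

\subsubsection{General Networks}

\begin{lemma}\label{lemReveal}
Let $C'$ be the conductance between $U$ and $V$ in the minor that results from revealing part of the random forest.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] If we reveal all edges outside a set $Q$, then $\E C'\le C\Pr[\gamma\text{ uses an edge of }Q]$.
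\item[(b)] If we reveal the branches of $h$ vertices, then $\E C'\le(h+1)C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a possible outcome, and let $Z'$ be the weight of the forests that produce it. By (F1) in the minor, $C'Z'$ is the weight of the linked forests $T$ that contain the edges found present and avoid those found absent. For such a $T$, the outcome is produced by $T-e$ for some unrevealed edge $e$ of its path $\gamma$. Summing over outcomes, $\E C'$ is $C$ times the expected number of outcomes consistent with a random linked forest.

In (a), at most one outcome is consistent with $T$, and none is if $\gamma$ avoids $Q$. In (b), the $h$ vertices attach to $\gamma$ in $T$ at no more than $h$ points. The outcome produced by $T-e$ depends only on which of the at most $h+1$ resulting segments contains $e$.
\end{proof}

\begin{lemma}\label{lemCubic}
In the merged network, $\sum_{z\neq V}\Pr[z\in\gamma]^3/\deg_w(z)\le1/C$. Consequently, for every set $Y$ of its vertices other than $V$,
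\[
\E|\gamma\cap Y|\le C^{-1/3}\Big(\sum_{z\in Y}\sqrt{\deg_w(z)}\Big)^{2/3}.
\]
\end{lemma}

\begin{proof}
Root the random spanning tree of the merged network at $V$, and let $\eta_z$ be the branch of $z$. Let $h_z$ be the probability, given $\eta_z$, that a random walk from $U$ first hits $\eta_z$ at $z$. By (F2), $\Pr[z\in\gamma\mid\eta_z]=h_z$. Jensen's inequality gives
\[
\Pr[z\in\gamma]^3\le\E[h_z^3]=\E[\mathbf 1_{z\in\gamma}\,h_z^2].
\]
Write $\Res$ for effective resistance. Suppose $z\in\gamma$, and let $g$ be the inverse of the Laplacian grounded on $\eta_z-z$. Then $g(U,z)=h_z\,g(z,z)$, and grounding $z$ as well lowers $g(U,U)$ by $g(U,z)^2/g(z,z)$. Therefore
\[
\Res(U,\eta_z-z)-\Res(U,\eta_z)=h_z^2\,\Res(z,\eta_z-z)\ge h_z^2/\deg_w(z).
\]
Summed along $\gamma$, the left side telescopes to $\Res(U,V)=1/C$. Taking expectations proves the first claim, and the second follows by H\"older's inequality.
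\end{proof}

\subsubsection{Planar Networks}

\begin{lemma}\label{lemTwo}
Suppose the network has at most $r$ edges, all with weights in $[1,2]$.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(a)] $\E|\cut|=O((rC)^{2/3})$.
\item[(b)] If the merged network is planar, then $\E|\cut|=O(r^{5/6}C^{1/6})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eqSwitch}, $\E|\cut|$ is at most $C$ times the expected length of $\gamma$. Since $\sum_z\sqrt{\deg_w(z)}=O(r)$, Lemma~\ref{lemCubic} gives (a).

For (b), let $H$ be the merged network. Suppose first that some edge $a$ joins $U$ to $V$. Forests correspond to spanning trees of $H$ that contain $a$, so by (F4) they correspond to spanning trees of $H^*-a^*$. The cut consists of $a$ and the edges of the dual tree path between the ends of $a^*$, which is empty if $a$ is a bridge. Otherwise, by (F1) and (F4), the resistance between these ends in $H^*-a^*$ equals the conductance between $U$ and $V$ in $H-a$, which is at most $C$. Lemma~\ref{lemCubic} applied to $H^*-a^*$, together with $C\ge1$, gives
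\begin{equation}\label{eqDual}
\E|\cut|=O(r^{2/3}C^{1/3}).
\end{equation}

In general, fix any edge $a$ and reveal the branches of its two ends. If $a\in\cut$, then $a$ joins $U$ to $V$ in the resulting planar minor, so~\eqref{eqDual} applies there. By Lemma~\ref{lemReveal}(b) and concavity, $\E[\mathbf 1_{a\in\cut}|\cut|]=O(r^{2/3}C^{1/3})$. Summing over $a$ gives $\E[|\cut|^2]=O(r^{5/3}C^{1/3})$, which implies (b).
\end{proof}

Merging $U$ and $V$ usually destroys planarity. The next definition captures the structure that survives in our application.

\begin{definition}
A vertex set $S$ is \emph{collapsible} if it can be divided into at most $14$ classes so that merging each class to one vertex gives a planar graph.
\end{definition}

\noindent When edges are contracted or deleted, the image of a collapsible set is collapsible: unite any classes whose images meet. Subsets of a collapsible set need not be collapsible.

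\begin{lemma}\label{lemCollapsible}
Suppose the network has at most $r$ edges, all with weights in $[1,2]$, and $U\cup V$ is collapsible. Then $\E|\cut|=O(r^{5/6}C^{1/6}\log 2r)$.
\end{lemma}

\begin{proof}
Merge the classes and embed the result in the plane. Then split each class vertex into leaves, one for each edge end at it. Regard these leaves as roots, and put each in $U$ or $V$ according to the root it came from. This changes neither the law of the forest, nor the cut, nor $C$. The leaves of each class inherit a cyclic order, which we break into a linear order.

We cover the pairs in $U\times V$ by \emph{blocks} $(U',V')$. For each ordered pair of distinct classes, take the $U$-leaves of the first and the $V$-leaves of the second. For each dyadic interval within a class, take the $U$-leaves of either half and the $V$-leaves of the other half. For every block, merging $U'$ and merging $V'$ preserves planarity. The blocks fall into $O(\log2r)$ families such that the blocks of one family share no roots.

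Fix a block, and let $W$ be the vertex set of the trees rooted in $U'\cup V'$. Given $W$, these trees form the random $(U'\cup V')$-forest of the subnetwork induced by $W$. Let $r_W$ be the number of edges of this subnetwork, and let $C_W$ be its conductance between $U'$ and $V'$. By Lemma~\ref{lemTwo}(b), the expected number of edges between $U'$-trees and $V'$-trees is $O(\E[r_W^{5/6}C_W^{1/6}])$.

Within a family the sets $W$ are disjoint, so the numbers $r_W$ sum to at most $r$. By (F1) in the subnetworks, $Z\cdot\E C_W$ is the weight of the linked forests whose path runs from $U'$ to $V'$. So the numbers $\E C_W$ sum to at most $C$. By H\"older's inequality, each family contributes $O(r^{5/6}C^{1/6})$.
\end{proof}

To reach arbitrary subsets of a collapsible set, we cut the network into pieces whose boundaries have small degrees. For an edge set $Q$, let $\deg_Q(z)$ be the number of edges of $Q$ at $z$.

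\begin{lemma}\label{lemDivision}
Let $H$ be planar with at most $r$ edges, and let $S$ be a set of $O(\sqrt r)$ vertices. The edges can be partitioned into \emph{pieces} $Q$ of size at most $\sqrt r$ such that
\[
\Psi:=\sum_Q\sum_{z\in\partial Q}\sqrt{\deg_Q(z)}=O(r^{3/4}).
\]
Here $\partial Q$ is the set of vertices of $Q$ that lie in $S$ or in another piece.
\end{lemma}

\begin{proof}
Start with one piece, and split any piece $Q$ that is too large as follows. Apply Theorem~\ref{thmDjidjev} a constant number of times, with weights $\deg_Q$ and costs $\sqrt{\deg_Q}$, until every component has weight at most $|Q|/2$. The total cost is $O(\sqrt{|Q|})$. Group together the edges that touch each component, and let each other edge be its own group. No group has more than $|Q|/2$ edges, so the groups can be divided into two new pieces of size at most $3|Q|/4$. These two pieces share only separator vertices, so $\Psi$ grows by $O(\sqrt{|Q|})$.

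The split pieces whose sizes lie in $[(4/3)^i\sqrt r,(4/3)^{i+1}\sqrt r)$ are disjoint. Summing over $i\ge0$, the total growth is $O(r^{3/4})$. The initial value of $\Psi$ is at most $\sqrt{2r|S|}=O(r^{3/4})$.
\end{proof}

\begin{lemma}\label{lemPlanarCut}
Let $H$ be planar with at most $r$ edges, all with weights in $[1,2]$. Suppose $U\cup V$ is contained in a collapsible set $S$ with $|S|=O(\sqrt r)$. Then
\[
\E|\cut|=O\big((r^{119/120}+r^{14/15}C^{1/9})\log 2r\big).
\]
\end{lemma}

\begin{proof}
Take the pieces of Lemma~\ref{lemDivision}. Call $z\in\partial Q$ \emph{heavy} in $Q$ if $\deg_Q(z)\ge r^{2/5}$, and \emph{light} otherwise. Each piece has at most $2r^{1/10}$ heavy vertices. Let $\ell_Q$ be the sum of $\deg_Q$ over its light vertices. Then
\begin{equation}\label{eqLight}
\sum_Q\ell_Q\le r^{1/5}\Psi=O(r^{19/20}).
\end{equation}

We bound $\E|\cut\cap Q|$ for one piece in three steps.

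\emph{Step 1: reveal the edges outside $Q$.} Let $C_Q$ be the conductance in the resulting minor. The first edge of $\gamma$ in any piece starts at $U$ or at a vertex shared by two pieces. Let $Y$ be the set of these vertices in the merged network, excluding $V$. Since the square root is subadditive, $\sum_{z\in Y}\sqrt{\deg_w(z)}=O(\Psi)$. Lemmas~\ref{lemReveal}(a) and~\ref{lemCubic} give
\begin{equation}\label{eqVisits}
\sum_Q\E C_Q\le C\,\E|\gamma\cap Y|=O\big((C\Psi)^{2/3}\big)=O(C^{2/3}r^{1/2}).
\end{equation}

\emph{Step 2: reveal the branches of the heavy vertices in that minor.} This merges the heavy vertices into the roots. By Lemma~\ref{lemReveal}(b), the new conductance $C'_Q$ satisfies $\E C_Q'=O(r^{1/10}\,\E C_Q)$. Let $X$ be the set of non-roots in the image of $S$. Any vertex of $Q$ that maps into $X$ belongs to $\partial Q$, since it is in $S$ or was merged along an edge outside $Q$. It is light, since it does not map to a root. So the edges at $X$ have total weight at most $2\ell_Q$.

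\emph{Step 3: make the vertices of $X$ roots.} The root set is now the whole image of $S$, so it is collapsible. Add each vertex of $X$ to $U$ or to $V$ by a fair coin. Take the potential that realizes $C'_Q$ and reset it to $0$ or $1$ on $X$. By Dirichlet's principle, the new conductance is at most $C'_Q+2\ell_Q$.

By (F3), we may couple the forests so that the new one is contained in the old one. An edge of the old cut then joins two different new trees, and their roots are not both old $U$-roots or both old $V$-roots. So this edge is in the new cut with probability at least $\frac12$ over the coins. Lemma~\ref{lemCollapsible} and concavity give
\[
\E|\cut\cap Q|=O\big(|Q|^{5/6}(r^{1/10}\,\E C_Q+\ell_Q)^{1/6}\log2r\big).
\]

Finally, sum over $Q$ by H\"older's inequality, using~\eqref{eqLight} and~\eqref{eqVisits}. The total is
\[
O\big(r^{5/6}(r^{3/5}C^{2/3}+r^{19/20})^{1/6}\log2r\big),
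\]
which gives the stated bound.
\end{proof}

\subsubsection{Arbitrary Weights}

\begin{proposition}\label{proSum}
Let $H$ be a planar network with at most $r$ edges and arbitrary positive weights. Let $B$ be a root set contained in a collapsible set of size $O(\sqrt r)$. Then, summing over the roots with $C_u(B)>0$,
\[
\sum_u\Pi_u(B)=O(r^{1-1/1200}\log2r).
\]
\end{proposition}

\begin{proof}
For integers $i$ and $j$, let $B_i$ be the set of roots with $2^i\le C_u(B)<2^{i+1}$, and let $E_j$ be the set of edges with $2^j\le w_e<2^{j+1}$. Let $N_{ij}$ be the expected number of pairs $(u,e)\in B_i\times E_j$ with $e\in\cut_u$. Writing $\omega=2^{j-i}$, we must bound $\sum_{i,j}\sqrt\omega\,N_{ij}$.

Put each root of $B_i$ into $U$ with probability $\frac12$, independently, and let $V=B\setminus U$. Then $N_{ij}\le4\,\E|\cut(U,V)\cap E_j|$. A linked forest for $(U,V)$ is a linked forest for $(\{u\},B-u)$ for some $u\in U$, so (F1) gives $C(U,V)\le2^{i+1}|B_i|$.

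Reveal all edges outside $E_j$, and divide the weights by $2^j$. The resulting minor has weights in $[1,2]$, and by Lemma~\ref{lemReveal}(a) its expected conductance is at most $2|B_i|/\omega$. We get three bounds:
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(i)] $N_{ij}\le2|E_j|$, because an edge borders at most two trees.
\item[(ii)] $N_{ij}=O\big((|E_j||B_i|/\omega)^{2/3}\big)$, by Lemma~\ref{lemTwo}(a) and concavity.
\item[(iii)] $N_{ij}=O(r^{119/120}\log2r)$ if $\omega\ge r^{-1/40}$, by Lemma~\ref{lemPlanarCut} and concavity.
\end{enumerate}
For a fixed $\omega$, each $j$ determines $i$. Summing over the $j$ with $|E_j|\le M$, H\"older's inequality gives
\begin{equation}\label{eqDiagonal}
\sum_j(|E_j||B_i|)^{2/3}\le\Big(\sum_j|E_j|^2\Big)^{1/3}|B|^{2/3}=O(r^{2/3}M^{1/3}).
\end{equation}

Let $\alpha=1/200$. In each of the following cases, the sum over $\omega$ is geometric.
\begin{itemize}\setlength{\itemsep}{0pt}
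\item Terms with $\omega<r^{-\alpha}$ contribute $O(r^{1-\alpha/2})$, by (i).
\item Terms with $\omega>r^{\alpha}$ contribute $O(r^{1-\alpha/6})$, by (ii) and~\eqref{eqDiagonal} with $M=r$.
\item Other terms with $|E_j|\le r^{1-\alpha}$ contribute $O(r^{\alpha/6}\cdot r^{1-\alpha/3})$, by (ii) and~\eqref{eqDiagonal}.
\item The remaining terms involve at most $r^\alpha$ values of $j$. By (iii), they contribute $O(r^{3\alpha/2}\cdot r^{119/120}\log2r)$.
\end{itemize}
Each contribution is $O(r^{1-1/1200}\log2r)$.
\end{proof}

\subsection{A Linear-Time Implementation}

\subsubsection{The Order of Release}\label{subOrder}

At a leaf, any order will do. At another node $x$, let $k=O(\sqrt{r_x})$ be the number of vertices to release, and suppose $k\ge1$. Put
\[
d=\big\lceil\sqrt{\log_2r_x}\,\big\rceil,\qquad K=\lceil k^{1/d}\rceil.
\]
Label these vertices, in their order along $c_x$, by the first $k$ strings of $[K]^d$ in lexicographic order. Draw independent uniform permutations $\sigma_1,\dots,\sigma_d$ of $[K]$. For each $y\in[K]^d$, in decreasing lexicographic order, release the vertex labeled $(\sigma_1(y_1),\dots,\sigma_d(y_d))$ if there is one.

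Going through all the strings takes time $O(K^d)=r_x^{1/2+o(1)}$. At every moment, the labels not yet released form at most $Kd+1=r_x^{o(1)}$ intervals.

\begin{lemma}\label{lemMonotone}
Let $\Pi_{uv}(B)$ be defined as in~\eqref{eqPi}, but with the event that $e$ joins the tree of $u$ to the tree of $v$. If $B'\subseteq B$ are root sets that contain $u$ and $v$, and $C_u(B')>0$, then $\Pi_{uv}(B)\le\Pi_{uv}(B')$.
\end{lemma}

\begin{proof}
Dirichlet's principle gives $C_u(B')\le C_u(B)$. If $e$ joins the trees of $u$ and $v$ in the $B$-forest, then it does so in every $B'$-forest that contains this forest. Now apply (F3).
\end{proof}

\begin{lemma}\label{lemOrder}
The expected number of pivots at node $x$ is at most $r_x^{1-1/1200+o(1)}$.
\end{lemma}

\begin{proof}
While $x$ is processed, every vertex on a hole of $x$ is a root. So the quantities $\Pi_u$ can be computed in the planar network $H$ that consists of the edges of $G$ in $R_x$, with the vertices of each hole merged. By~\eqref{eqSwitch}, each term of~\eqref{eqPi} equals $\sqrt{\Pr[e\in\cut_u]\Pr[e\in\gamma]}\le1$. Hence a leaf has $O(1)$ expected pivots, and we may assume that $x$ is not a leaf.

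Let $B_0$ consist of the merged holes, together with $\rho$ if it lies in $R_x$. It is a root set of $H$ because $G$ is connected. Let $S$ consist of $B_0$ and the vertices of $c_x$. Contracting $c_x$ in the graph with its holes triangulated shows that $S$ is collapsible. One class is $c_x$ with the holes it meets, and there are at most $13$ others. By Proposition~\ref{proSum}, there is a number $P=O(r_x^{1-1/1200}\log r_x)$ such that $\sum_{u\in B\setminus B_0}\Pi_u(B)\le P$ whenever $B_0\subseteq B\subseteq S$.

Fix a step $y$. Let $u$ be its label, and let $B_y$ be the root set just before it. We identify vertices with their labels, and unused labels contribute zero. Put $Y_j=\sigma_j(\{1,\dots,y_j\})$. Given the sets $Y_j$, the label $u$ is uniform on $Y_1\times\dots\times Y_d$. Let $M$ be an independent uniformly random subset of $[K]$. For $1\le\ell\le d$ define
\[
B^\ell=B_0\cup\big\{z:\ z_j\in Y_j\text{ for all }j\le\ell,\ \text{ and either }z_\ell\in M\text{ or }z_j\in Y_j\text{ for all }j>\ell\big\}.
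\]
This set contains $Y_1\times\dots\times Y_d$, and it depends on the permutations only through the sets $Y_j$.

If $u_\ell\notin M$, then $B^\ell\subseteq B_y$. Indeed, take a label $z\ne u$ in $B^\ell$, and let $j$ be the first position at which it differs from $u$. If $j\le\ell$ then $z_j\in Y_j$. If $j>\ell$ then $z_\ell=u_\ell\notin M$, so again $z_j\in Y_j$. In both cases $z$ comes after $u$ in the order.

Now take $v\in B_y-u$. If $v\notin B_0$, let $\ell$ be the first position at which $v$ differs from $u$. Then $v_\ell\in Y_\ell$. With probability $\frac14$ we have $u_\ell\notin M$ and $v_\ell\in M$, and then $u,v\in B^\ell\subseteq B_y$. If $v\in B_0$, the same conclusion holds for $\ell=1$ whenever $u_1\notin M$. Summing Lemma~\ref{lemMonotone} over $v$ gives
\[
\Pi_u(B_y)\le4\sum_{\ell=1}^d\E_M\big[\Pi_u(B^\ell)\big].
\]
Averaging over $u\in Y_1\times\dots\times Y_d$, we get $\E\,\Pi_u(B_y)\le4dP/(y_1\cdots y_d)$. The sum over $y$ is at most $4d(1+\ln K)^dP=r_x^{o(1)}P$. Lemma~\ref{lemPivots} completes the proof.
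\end{proof}

\subsubsection{Data Structures and Runtime Proof}\label{subRuntime}

\begin{lemma}\label{lemData}
After $O(m)$ setup time, node $x$ can be processed in amortized time $r_x^{o(1)}$ per pivot, plus $r_x^{1/2+o(1)}$.
\end{lemma}

\begin{proof}
Each root stores its value of $\dv I$. Each edge of $G$ stores two \emph{residuals}, its distances to the two ends of its present segment. These are measured in current on a riser and in potential on a tread. Algorithm~\ref{algRelease} needs no other numbers. Virtual edges, and the auxiliary links introduced below, have infinite residuals.

\emph{Opening edges.} Assign each edge of $\hat G$ to the lowest node $x$ such that $\Phi_x$ contains both of its faces. All assignments of edges and vertices can be found in linear time by nearest common ancestor queries. At a leaf, we \emph{open} the assigned edges at the start. At any other node they lie on $c_x$, and we open each one just before the first release of one of its ends, or else when we finish the node. Thus every edge at a released vertex, or at the vertex $u$ being released, is open. While $x$ is processed, no open edge separates a face in $\Phi_x$ from a face outside it.

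\emph{The primal forest.} Create one dynamic-tree node for each incidence of a vertex with a face of $\hat G$. An edge of $F$ is stored as a link between the nodes of its two ends in one fixed adjacent face. When an edge is opened, at each of its ends we link the two nodes on either side of it. We omit one fixed such link at each vertex, so that the nodes of a vertex never form a cycle.

Both ends of an edge are still roots when it is opened. Each dynamic tree contains exactly one linked group of nodes belonging to a root, and we root the tree there. The trees used at $x$ involve only faces in $\Phi_x$, so they have size $O(r_x)$. The path of a push consists of the entering edge and the paths from its two ends to their roots. Hence a push, and the resulting change to $F$, take $O(1)$ dynamic-tree operations.

\emph{The dual forest.} Let $D$ be the graph on $\Phi_x$ formed by the duals of the open edges that are not in $F$. We store a spanning forest of $D$ in dynamic trees, which again have size $O(r_x)$. We keep its other edges in a list of \emph{extra} edges. The list of a node starts as the union of the lists of its children.

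Since $R_x$ is connected, Euler's formula shows that the number of extra edges is one less than the number of components of $R_x$ after the edges dual to $D$ are deleted. In that graph, every vertex is connected through $F$ to a root, and the boundary of each hole is connected. Two consecutive unreleased labels, other than $u$, are either joined by an unopened edge of $c_x$, or are each joined by an unopened edge to a hole or to $\rho$. So there are $g=O(Kd)=r_x^{o(1)}$ extra edges, and $O(1)$ at a leaf. An insertion into $D$ takes $O(1)$ operations. A deletion takes $O(g)$ operations, as we scan the list for a replacement.

\emph{Raising.} The edges of $\hat G$ that leave the tree of $u$ are open and not in $F$. Directed outward, they form a circulation in $D$ with values in $\{0,\pm1\}$. This circulation is a signed sum of the fundamental cycles of the extra edges. The coefficient of each extra edge is found by two root queries in the primal forest.

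The $O(g)$ tree paths in these cycles break into $O(g)$ subpaths at their ends and branch points, and the circulation is constant on each subpath. We find the subpaths and their values from pairwise nearest common ancestors. The raise then consists of one minimum query and one update on each subpath or extra edge of nonzero value. This takes $g^{O(1)}$ operations.

Every operation costs $O(\log r_x)$. Node $x$ opens $O(\sqrt{r_x})$ edges and releases $O(\sqrt{r_x})$ vertices, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRuntime}]
Embedding, triangulating and decomposing $G$ take linear time. By Lemmas~\ref{lemOrder} and~\ref{lemData}, node $x$ takes expected time $r_x^{1-1/1200+o(1)}=O(r_x^{1-1/2400})$. By Theorem~\ref{thmKMS}(c), these times sum to $O(m)$.
\end{proof}

\subsection{Exact and Approximate Balance}

\begin{proof}[Proof of Theorems~\ref{thmExact} and~\ref{thmApprox}]
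Sample $\tau$ by Theorem~\ref{thmMain}, root it, and compute the population below every edge in one traversal. This identifies all edges that give $q$-balanced partitions, which proves Theorem~\ref{thmApprox}.

For Theorem~\ref{thmExact}, let $N$ be the total population, and mark the edges below which the population is a multiple of $N/k$. Every edge of a split into $k$ equal parts is marked. Deleting all marked edges leaves parts whose populations are positive multiples of $N/k$. So a split exists exactly when $k-1$ edges are marked, and then these edges give it.
\end{proof}

\section{Future Directions}

The exponent $1-1/1200$ in Proposition~\ref{proSum} is unlikely to be close to the truth. It would be useful to know whether the separator vertices can simply be released in their order along the cycle. That would leave only $O(1)$ extra dual edges and give a much simpler implementation, which could be compared in practice with that of~\cite{CPPT}.

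Lemmas~\ref{lemEquilibrium}, \ref{lemPivots}, \ref{lemReveal} and~\ref{lemCubic} hold in all networks. Planarity enters through the separators, the dual bound~\eqref{eqDual} and the dual dynamic forest. We do not know whether Theorem~\ref{thmMain} extends to graphs that exclude a fixed minor, or to all graphs.

Finally, we have bounded the cost of one attempt to split a tree. The number of attempts that a recombination chain needs from a typical state is a separate question.

\appendix
\section{Appendix: Exact sampling on the word RAM}\label{appPrecision}

Suppose the weights are positive integers of size $m^{O(1)}$. We show how to follow the real-number algorithm exactly, generating the bits of the phases on demand, in expected time $O(m)$.

\head{Stored numbers}
Record for each edge the index of the segment of $\Gamma_{\theta_e}$ on which it lies. During a release, $|t|\le|N(\xi)|/C\le\frac12\sqrt{m/C}$. The vector $p$ is the sum of $t\sqrt w\,dh$ and an orthogonal projection of $-\xi$, so $\|p\|_2\le\sqrt m$. The indices are therefore $O(\sqrt m)$.

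The algorithm only adds, subtracts and compares the \emph{inputs}
\[
\sqrt{w_e}/2,\qquad 1/\sqrt{w_e},\qquad\theta_e\sqrt{w_e},\qquad\theta_e/\sqrt{w_e}.
\]
At the end of a raise or a push, the forest, the indices and the pivot edge determine all potentials by sums along forest paths, and all currents by conservation. So every residual, and every stored value of $\dv I$, is an integer combination of the inputs with coefficients of size $m^{O(1)}$. This combination does not depend on the history of the run.

We run the data structures on the inputs rounded to $b=\kappa\log m$ binary places, for a large constant $\kappa$. Each rounded input takes $O(1)$ words. It can be computed in $O(1)$ time by a table lookup and a constant number of Newton steps. Additions are exact, so errors do not accumulate. As long as we choose the correct pivots, every stored number is within $m^{O(1)}2^{-b}$ of its true value.

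\head{Decisions}
The algorithm decides the sign of $J$ at the start of each release, and it decides which candidate is smallest in each raise or push. For the second kind of decision we query the two smallest stored candidates. If the error bound does not settle a decision, we recompute all candidates from the forest and the indices, using $2b,4b,8b,\dots$ places until it is settled. An attempt with $b'$ places takes time polynomial in $m$ and $b'$. The run therefore makes exactly the same pivots as the real-number algorithm.

It remains to bound the expected number of decisions whose true margin is less than $\delta$. There are three cases.
\begin{itemize}\setlength{\itemsep}{0pt}
\item The decision is the initial sign of $J=N(\xi)$. Some edge has $|dh(e)|\ge1/m$, so $N(\xi)$ has density at most $m$.
\item The phase ends the release. Then some edge of the equilibrium for $B-u$ is within $m^{O(1)}\delta$ of a corner. By Lemma~\ref{lemEquilibrium}, this has probability $m^{O(1)}\delta$.
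\item The phase ends at a corner state with $tJ\le0$. Then $|J|<\delta$, or a second edge is within $m^{O(1)}\delta$ of a corner. By~\eqref{eqJ} and~\eqref{eqCount}, and since $C\ge1/m$, the expected number of such states is $m^{O(1)}\delta$.
\end{itemize}
Over all releases, the expected number of these decisions is $m^{O(1)}\delta$. The expected time spent on recomputation is therefore at most
\[
\sum_{j\ge0}(m\,2^jb)^{O(1)}\,2^{-2^jb},
\]
which is $O(1)$ when $\kappa$ is large enough.

\end{document}
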